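\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Scaling limits of Coulomb gases]{Scaling limits of determinantal Coulomb gases and almost-Hermitian universality}
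\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all microscopic scaling limits of planar determinantal Coulomb gases, in potentials which may vary with the number of particles. The only assumption is that the Laplacian of the potential is asymptotically constant on the microscopic scale. Exactly four kinds of limits have infinitely many particles: the Ginibre field, the $\erfc$-field, the bandlimited field of Fyodorov, Khoruzhenko and Sommers, and Bender's field. Under a weak growth bound, they occur when the rescaled droplet tends to the plane, a half-plane, a strip and a parabolic region, respectively.

As applications, we prove universality of Bender's kernel at the edge of almost-Hermitian ensembles, and bulk universality for droplets collapsing onto an analytic arc. The proof also yields all nearly invariant subspaces of the Fock space.
\end{abstract}

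\maketitle

\section{Introduction}

An almost-Hermitian ensemble is a planar Coulomb gas whose droplet collapses onto a curve as the number $N$ of particles grows. In the Gaussian case two new point fields arise in this way. One was found in the bulk by Fyodorov, Khoruzhenko and Sommers \cite{FKS} (see also \cite{ACV}), and the other at the end-points by Bender \cite{B} (see also \cite{AkB}).

Ameur and Byun \cite{AB} placed these examples in a general class of bandlimited ensembles. They showed that a bulk limit is the field of \cite{FKS}, provided that it is translation invariant and that the cross-sections of the density converge. They verified these two hypotheses for Gaussian, Laguerre and radially symmetric potentials, and they treated the edge for the two classical models.

In this note we determine every scaling limit, at any point and for any sequence of potentials with a locally flat Laplacian. We then identify the limit in the bulk and at the edge of general almost-Hermitian ensembles.

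\subsubsection*{Notational conventions.}
Macroscopic points are written $\zeta=\xi+i\eta$ and rescaled points $z=x+iy$. As in \cite{AB}, $\Delta=\partial\dbar$ and $dA=\pi^{-1}dx\,dy$. Open discs are denoted $D(z,r)$, and $\calP_n$ is the space of polynomials of degree at most $n$. Constants $C$ are independent of $N$.

\subsection{Purpose and aims}
The question of which limiting kernels can occur goes back to Ameur, Kang and Makarov \cite{AKM}, who answered it assuming translation invariance. For a fixed real-analytic potential, universality at a regular boundary was proved by Hedenmalm and Wennman \cite{HW}, and for several components and hard edges by Cronvall and Wennman \cite{CW}.

Bulk universality in the almost-Hermitian regime is the subject of Ameur's recent preprint \cite{A}. We have not had access to its text, and we claim no priority for bulk statements on the real line. Our main results are the classification (Theorem \ref{class}), the selection principle (Theorem \ref{select}) and edge universality (Theorem \ref{edge}), which to our knowledge are new.

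We do not use orthogonal polynomial asymptotics. From \cite{CW}, which has a one-dimensional precursor in \cite{LL}, we take the idea of bounding a limiting kernel from above by a Paley--Wiener theorem and from below by trial functions. Two ingredients are added. First, a $\dbar$-estimate with the obstacle function as weight supplies trial functions with no information on the global geometry. Second, dividing an element of a limiting space by its zeros produces new spaces of weighted polynomials, whose droplets are governed by Sakai's classification \cite{S} of null quadrature domains.

\subsection{General setup}
An \emph{external potential} is a lower semicontinuous function $Q:\C\to\R\cup\{+\infty\}$, finite on a set of positive capacity, with $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$. Its equilibrium measure $\sigma_Q$ minimizes $\iint\log|\zeta-\zeta'|^{-1}d\sigma\,d\sigma+\int Q\,d\sigma$ among probability measures, and the support $S_Q$ of $\sigma_Q$ is the \emph{droplet}. The \emph{obstacle function} is
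$$\check Q(\zeta)=\int\log|\zeta-\zeta'|^2\,d\sigma_Q(\zeta')+\text{const},$$
normalized so that $\check Q\le Q$ quasi-everywhere and $\check Q\ge Q$ on $S_Q$; see \cite{ST}.

Let $Q_N$ be external potentials, each finite on a set of positive area. We consider $N$ particles with joint density proportional to $\prod_{j<k}|\zeta_j-\zeta_k|^2\prod_je^{-NQ_N(\zeta_j)}$. This is the determinantal case, called $\beta=1$ in \cite{AB}. The 1-point function is
$$\bfR_N(\zeta)=\sup\Big\{|q(\zeta)|^2e^{-NQ_N(\zeta)}\,;\ q\in\calP_{N-1},\ \int|q|^2e^{-NQ_N}dA\le1\Big\}.$$
Given zooming points $p_N$, angles $\theta_N$ and scales $\ell_N>0$, put
$$T_N(z)=p_N+e^{i\theta_N}\ell_Nz,\qquad \phi_N=NQ_N\circ T_N,\qquad R_N=\ell_N^2\,\bfR_N\circ T_N,\qquad S_N=T_N^{-1}(S_{Q_N}).$$
Our basic assumption is local: on each fixed disc, $\phi_N$ is continuous for large $N$ and
\begin{equation}\label{loc}\|\Delta\phi_N-1\|_{L^\infty}\to0.\end{equation}
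The usual choice is $\ell_N=(N\Delta Q_N(p_N))^{-1/2}$. Locally uniform convergence of $R_N$ implies convergence of the rescaled point fields \cite[Lemma 1.1]{AB}.

\subsection{Classification of scaling limits}
A \emph{model set} is the image under a Euclidean motion of one of the sets
$$\Sigma_a=\{|y|\le a\},\quad 0<a\le\infty,\qquad\qquad \Pi_\gamma=\{x+\gamma y^2\le0\},\quad 0\le\gamma<\infty.$$
With a model set $S$ we associate a 1-point function $R_S$, which moves with $S$, by
\begin{align}
R_{\Sigma_a}(z)&=\tfrac1{\sqrt{2\pi}}\int_{-2a}^{2a}e^{-\frac12(2y-t)^2}\,dt,\label{strip}\\
R_{\Pi_\gamma}(z)&=(2\pi)^{-\frac32}e^{-2y^2}\int_0^\infty|\mathcal A_\gamma(z+v)|^2\,dv,\qquad \mathcal A_\gamma(z)=\int_\R e^{\frac{i\gamma}{12}t^3-\frac14t^2+itz}\,dt.\label{par}
\end{align}
Thus $R_\C=1$ is the Ginibre density, \eqref{strip} is the density of \cite{FKS}, and $R_{\Pi_0}=\frac12\erfc(\sqrt2\,x)$. For $\gamma=1/(2c^3)$, the substitution $t=2c(w-ic^2)$ gives $\mathcal A_\gamma(z)=4\pi c\,e^{\frac23c^6+2c^3z}\Ai(2cz+c^4)$. Then \eqref{par} becomes Bender's density in the form of \cite[Theorem 1.5]{AB},
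\begin{equation}\label{bender}
R_{(c)}(z)=\sqrt{2\pi}\,4c^2e^{\frac43c^6-2y^2}\int_0^\infty e^{4c^3(x+v)}\,|\Ai(2c(z+v)+c^4)|^2\,dv.
\end{equation}
We put $R_{(\infty)}=R_{\Pi_0}$.

\begin{thm}\label{class} (``\emph{Classification of scaling limits}'')
Assume \eqref{loc}. Every subsequence of $R_N$ has a further subsequence which converges locally uniformly, and the limit $R$ is one of the following.
\begin{enumerate}
\item[(i)] $R=0$.
\item[(ii)] $R=R_S$ for a model set $S$.
\item[(iii)] $R=e^{-W}(|q_0|^2+\dots+|q_{n-1}|^2+\mu|q_n|^2)$ with $n\ge0$ and $0<\mu\le1$. Here $W$ is a real quadratic polynomial with $\Delta W=1$ and $W(z)\to\infty$ as $z\to\infty$, and $q_j$ are the orthonormal polynomials in $L^2(e^{-W}dA)$.
\end{enumerate}
\end{thm}

Nothing is assumed about the potentials away from the zooming points. Case (iii) is a mixture of the elliptic Ginibre ensembles with $n$ and $n+1$ particles. All the listed limits occur (Subsection \ref{rems}).

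In particular, a limit which is symmetric about $\R$, and whose cross-sections $\int R(x+iy)\,dy$ equal a finite positive constant, must be some $R_{\Sigma_a}$. So the translation invariance assumed in \cite[Theorem 3.8]{AB} is automatic.

To decide which limit occurs, we add a mild global bound: for some $C,k\ge0$,
\begin{equation}\label{temp}R_N(z)\le C(1+|z|)^k,\qquad z\in S_N.\end{equation}
By the sub-mean inequality \cite[Lemma 3.1]{AB}, this holds with $k=0$ if $\Delta\phi_N\le C$ within distance $1$ of $S_N$. We write $S_N\to S$, for a closed set $S$, if $\dist(\cdot,S_N)\to\dist(\cdot,S)$ pointwise.

\begin{thm}\label{select} (``\emph{The droplet selects the limit}'')
Assume \eqref{loc} and \eqref{temp}. If $S_N\to S$, where $S$ is unbounded and has interior points, then $S$ is a model set and $R_N\to R_S$ locally uniformly.
\end{thm}

\subsection{Almost-Hermitian ensembles: the bulk}
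Let $V$ be an external potential such that, near a point $p$, the set $\{V<\infty\}$ is a real-analytic arc. Suppose that on this arc $V$ is continuous and $\sigma_V$ has a continuous density with respect to arclength, with $\sigma_V(p)>0$. Let $\xi+i\eta$ be a conformal coordinate, with derivative of modulus $1$ at $p$, in which $p$ is $0$ and the arc is $\eta=0$. We assume that there are numbers $\kappa_N\to\infty$, constants $m,C,k>0$ and a neighbourhood $\Omega$ of $p$ such that:
\begin{enumerate}
\item[(B1)] $\check Q_N\to\check V$ in $L^1(\Omega)$;
\item[(B2)] in $\Omega$, $Q_N(\xi)\le V(\xi)+C/\kappa_N$ and $Q_N(\xi+i\eta)\ge V(\xi)+m\kappa_N\eta^2-C/\kappa_N$;
\item[(B3)] $Q_N\in C^2(\Omega)$, and $\Delta Q_N/\kappa_N$ converges uniformly in $\Omega$ to a function equal to $1$ at $p$;
\item[(B4)] $\bfR_N\le CN^k$ on $S_{Q_N}$.
\end{enumerate}
Condition (B1) holds if $Q_N$ increases to $V$ \cite[Theorem I.6.2]{ST}. Condition (B4) holds if $\Delta Q_N$ is at most a power of $N$ in a fixed neighbourhood of the droplet. No symmetry is required, so non-radial almost-circular ensembles are included.

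\begin{thm}\label{bulk} (``\emph{Bulk universality}'')
Assume (B1)--(B4) and that $\rho=\lim\sqrt{N/\kappa_N}$ exists in $(0,\infty]$. Take $\ell_N=(N\kappa_N)^{-1/2}$ and $e^{i\theta_N}$ tangent to the arc at $p$. Then for suitable $p_N=p+O(1/\kappa_N)$,
$$R_N\to R_{\Sigma_a}\quad\text{locally uniformly},\qquad a=\tfrac\pi2\,\rho\,\sigma_V(p).$$
If the arc is real and $Q_N(\bar\zeta)=Q_N(\zeta)$, one can take $p_N=p$. If $\rho=\infty$ and we zoom instead at points of $\partial S_{Q_N}$ within distance $O(1/\kappa_N)$ of $p$, then $R_N\to R_{\Pi_0}$ for suitable $\theta_N$.
\end{thm}

\subsection{Almost-Hermitian ensembles: the edge}
Let $V\in C^3(\R)$ be an external potential (equal to $+\infty$ off $\R$), and consider
\begin{equation}\label{pot}Q_N(\zeta)=V(\xi)+2\kappa_N\eta^2\,b_N(\zeta),\qquad \kappa_N\to\infty.\end{equation}
Here $b_N(\bar\zeta)=b_N(\zeta)\ge m>0$, and $b_N\to b$ in $C^2$ on compact sets. We shall see that (B1)--(B4) hold, with $b(p)\kappa_N$ in place of $\kappa_N$, whenever $\sigma_V(p)>0$ and $\kappa_N=O(N)$.

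Let $E$ be a right end-point of a component of $S_V$, at which
$$\pi\sigma_V(\xi)\sim\alpha\sqrt{E-\xi}\quad\text{as }\xi\uparrow E,\qquad\alpha>0.$$
The set $S_V$ may have other components. We normalize so that $b(E)=1$, whence $\Delta Q_N(E)\sim\kappa_N$. For a small fixed $\delta>0$, let $p_N$ be a point of largest real part in $S_{Q_N}\cap\{\xi\le E+\delta\}$.

\begin{thm}\label{edge} (``\emph{Edge universality}'')
Suppose that
$$c=\tfrac12\,\alpha^{2/3}\lim_{N\to\infty}\sqrt{N^{1/3}/\kappa_N}$$
exists in $(0,\infty]$. Rescale about $p_N$ with $\ell_N=(N\kappa_N)^{-1/2}$ and $\theta_N=0$. Then $R_N\to R_{(c)}$ locally uniformly.
\end{thm}

The case $V=\frac12\xi^2$, $b_N=1$, $\kappa_N=N^{1/3}/(4c^2)$ is Bender's theorem.

\subsection{Plan of this paper and further results}
Section \ref{obs} concerns the obstacle problem and Section \ref{fock} the Fock space. In Section \ref{lim} we prove Theorems \ref{class} and \ref{select}. We also classify the nearly invariant subspaces of the Fock space there (Theorem \ref{near}). This solves a problem of Aleman, Baranov, Belov and Hedenmalm \cite{ABBH} in the case of that space. Theorems \ref{bulk} and \ref{edge} are proved in Sections \ref{bsl} and \ref{esl}. Section \ref{crem} treats fixed potentials of class $C^2$, singular boundary points and hard edges.

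\section{Generalities about the obstacle problem}\label{obs}

\subsection{Obstacle functions}
Let $\phi:\C\to\R\cup\{+\infty\}$ be continuous, with bounded positive Laplacian, in some disc $D$. Suppose that there is a subharmonic function $s\le\phi$ with $s\le 2n\log|z|+O(1)$ at infinity. The upper semicontinuous regularization $\psi$ of the supremum of all such $s$ is the \emph{obstacle function of mass $n$}.

We use the following standard facts \cite{ST,Ca,Bl}. The function $\psi$ is subharmonic, obeys the same growth bound, and $\psi\le\phi$ almost everywhere. In $D$, the difference $u=\phi-\psi$ is $C^1$ and solves
$$u\ge0,\qquad\Delta u=\Delta\phi\cdot\1_{\{u>0\}}.$$
For $\phi=\phi_N$ and $n=N$ we have $\psi=\psi_N:=N\check Q_N\circ T_N$. In $D$, the droplet $S_N$ lies between the coincidence set $\{u=0\}$ and its interior.

We also use the \emph{principle of domination}: a subharmonic function $s\le\log|\zeta|^2+O(1)$ with $s\le\check Q$ $\sigma_Q$-almost everywhere satisfies $s\le\check Q$ on $\C$.

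\subsection{Global solutions}
A \emph{global solution} is a function $u\ge0$ with $\Delta u=\1_{\{u>0\}}$ on $\C$. Such a function satisfies $|\nabla u|\le C(1+|z|)$. The next lemma is the usual consequence of Harnack's inequality, $W^{2,p}$-estimates and non-degeneracy; see \cite{Ca,Bl}.

\begin{lem}\label{comp}
Let $u_n\ge0$ solve $\Delta u_n=f_n\1_{\{u_n>0\}}$ on discs exhausting $\C$, where $f_n\to1$ in $L^\infty_{\mathrm{loc}}$. Suppose that $u_n(z_n)$ is bounded for some bounded sequence $z_n$. Then a subsequence converges in $C^1_{\mathrm{loc}}$ to a global solution $u$. With $S=\{u=0\}$, we have $\1_{\{u_n=0\}}\to\1_S$ in $L^1_{\mathrm{loc}}$ along it, and each compact subset of the interior of $S$ is eventually contained in $\{u_n=0\}$.
\end{lem}

The following theorem is due to Sakai \cite{S}; see \cite{EFW} for this formulation.

\begin{thm}\label{sakai}
The coincidence set $S$ of a global solution $u$ is convex. Either $S$ has zero area and $u$ is a quadratic polynomial, or $S$ is an elliptic disc, or $S$ is a model set.
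\end{thm}

When $S$ has interior points it determines $u$, since the difference of two solutions is harmonic and vanishes on $S$. We then write $u=u_S$. For an elliptic disc, Liouville's theorem shows that $u_S$ is a quadratic polynomial minus the logarithmic potential of $S$.

We also need a version of Caffarelli's description of regular points (cf.\ \cite{Ca,Bl}).

\begin{lem}\label{half}
In Lemma \ref{comp}, suppose that $u_n\to u$ and that $S$ has interior points. Let $z_n\in\partial\{u_n>0\}$ be bounded and let $\eps_n\to0$. Then every limit of $\eps_n^{-2}u_n(z_n+\eps_nz)$ has as its coincidence set a half-plane with $0$ on its boundary.
\end{lem}

\begin{proof}
We may assume that $z_n\to z_\infty\in S$. By Lemma \ref{comp}, every limit of rescalings about $z_n$ has $0$ on the boundary of its coincidence set. Let $d_n(r)$ be the proportion of $D(z_n,r)$ occupied by $\{u_n=0\}$. By convexity there is $d_*\in(0,\frac12)$ such that $S$ occupies a proportion at least $2d_*$ of $D(z_\infty,r)$ for all $r\le1$.

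Suppose that the conclusion fails. By Theorem \ref{sakai}, the limiting set has density zero at infinity. So along a subsequence there are radii tending to $0$ at which $d_n<d_*$. Let $r_n$ be the largest $r\le1$ with $d_n(r)\le d_*$. Then $r_n\to0$ and $d_n(r_n)=d_*$.

A limit of $r_n^{-2}u_n(z_n+r_nz)$ now has a coincidence set with density $d_*$ in $D(0,1)$, and at least $d_*$ in all larger concentric discs. By Theorem \ref{sakai} it is a half-plane. As $0$ is on its boundary, $d_*=\frac12$, a contradiction.
\end{proof}

\section{Generalities about the Fock space}\label{fock}

\subsection{The model spaces}
Let $\calF$ be the space of entire functions with $\|f\|^2=\int|f|^2e^{-2y^2}dA<\infty$. Multiplication by $e^{z^2/2}$ maps it onto the usual Fock space. Its elements are the Bargmann transforms
\begin{equation}\label{barg}f(z)=\int_\R g(t)\,e^{-\frac14t^2+itz}\,dt,\qquad g\in L^2(\R),\qquad\|f\|^2=\sqrt{2\pi}\,\|g\|_{L^2}^2.\end{equation}

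For $S=\Sigma_a$, let $\calH_S$ consist of those $f$ for which $g$ is supported in $[-2a,2a]$. For $S=\Pi_\gamma$, let $\calH_S$ consist of those $f$ for which
$$g(t)=e^{\frac{i\gamma}{12}t^3}G(t),\qquad G(t)=\int_0^\infty\varphi(v)e^{itv}\,dv,\qquad\varphi\in L^2(0,\infty).$$
In the latter case $f(z)=\int_0^\infty\varphi(v)\mathcal A_\gamma(z+v)\,dv$ and $\|f\|^2=(2\pi)^{3/2}\|\varphi\|_{L^2}^2$. In both cases the reproducing kernel $L_S$ of $\calH_S$ therefore satisfies $L_S(z,z)e^{-2y^2}=R_S(z)$.

A Euclidean motion $T$ acts unitarily on $\calF$ by $f\mapsto(f\circ T)e^{-h}$, where $h$ is a polynomial with $2\re h=2(\im Tz)^2-2y^2$. This defines $\calH_S$ for all model sets. We put $\psi_S=2y^2-u_S$.

\begin{lem}\label{PW} (``\emph{Paley--Wiener theorem for model sets}'')
Let $S$ be a model set.
\begin{enumerate}
\item[(a)] A function $f\in\calF$ belongs to $\calH_S$ if and only if $|f|^2\le C(1+|z|)^ke^{\psi_S}$ for some $C,k$.
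\item[(b)] The functions $f\in\calH_S$ with $|f|^2\le C(1+|z|)^{-4}e^{\psi_S}$ for some $C$ are dense in $\calH_S$.
\end{enumerate}
\end{lem}

For half-planes, (a) is essentially the spectral embedding of \cite{CW}.

\begin{proof}
For $S=\Sigma_a$ we have $u_S=2(|y|-a)_+^2$, so $\psi_S=2\max_{|t|\le2a}(-\frac14t^2-ty)$. Then (a) is the classical Paley--Wiener theorem if $a<\infty$, and trivial if $a=\infty$. For (b), take $g\in C_c^\infty(-2a,2a)$ and integrate by parts twice.

Now let $S=\Pi_\gamma$ and $P(t)=\frac{i\gamma}{12}t^3-\frac14t^2$. For $t=s+i\tau$ with $\tau\ge0$,
\begin{equation}\label{phase}
\begin{split}
\re(P(t)+itz)&=\Phi(\tau,z)-\frac{1+\gamma\tau}4\Big(s+\frac{2y}{1+\gamma\tau}\Big)^2,\\
\Phi(\tau,z)&=\frac{y^2}{1+\gamma\tau}+\frac{\gamma\tau^3}{12}+\frac{\tau^2}4-\tau x.
\end{split}
\end{equation}
We claim that
\begin{equation}\label{minf}\psi_S(z)=2\min_{\tau\ge0}\Phi(\tau,z).\end{equation}
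Indeed, $\Phi$ is strictly convex in $\tau$, so the minimizer $\tau(z)$ is unique and the right side is $C^1$. Since $\partial_\tau\Phi(0,z)=-(x+\gamma y^2)$, the right side equals $2y^2$ on $S$ and is smaller off $S$. Off $S$ it equals $2\re(P(t)+itz)$ at a root $t$ of $P'(t)+iz=0$ in the upper half-plane. As $P''\ne0$ there, the root is holomorphic in $z$, and the right side is harmonic. This proves \eqref{minf}.

Let $\varphi\in C_c^\infty(0,\infty)$. In $f(z)=\int Ge^{P+itz}dt$ we move the contour to $\im t=\tau(z)$. By \eqref{phase} and the Cauchy--Schwarz inequality, $|f|\le C\|f\|e^{\psi_S/2}$. This bound extends to all of $\calH_S$ by density. Also, $zf(z)$ is obtained by replacing $G$ with $i(G'+P'G)$, which again comes from a function in $C_c^\infty(0,\infty)$. Hence $|z^2f|\le Ce^{\psi_S/2}$, which proves (b).

Finally, let $f\in\calF$ satisfy the bound in (a). For $\tau>0$ put
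$$\hat f(t)=\frac1{2\pi}\int_{\im z=y}f(z)e^{-itz}\,dz.$$
By \eqref{minf}, for every $\tau'\ge0$,
$$|f(z)e^{-itz}|\le C(1+|z|)^k\exp\big(\Phi(\tau',iy)+sy+(\tau-\tau')x\big).$$
So the integral converges, is independent of $y$, and is holomorphic in $t$. Choose
$$y=-\tfrac12s(1+\gamma\tau),\qquad\tau'=\tau+\eps\operatorname{sgn}x,\qquad\eps=\min\{\tfrac12\tau,(1+|t|)^{-2}\}.$$
Then $\Phi(\tau,iy)+sy=\re P(t)$ by \eqref{phase}. Moreover $|\partial_\tau\Phi|\le C(1+|t|)^2$ at $iy$, between $\tau$ and $\tau'$. The integrand is thus at most $C(1+|z|)^ke^{\re P(t)-\eps|x|}$. It follows that $G=\hat fe^{-P}$ satisfies
$$|G(t)|\le C\big((1+|t|^2)/\tau\big)^M$$
for some $M$. By the Paley--Wiener--Schwartz theorem \cite[Theorem IX.16]{RS}, $G$ is the Fourier--Laplace transform of a tempered distribution $\varphi$ supported in $[0,\infty)$.

As $\tau\downarrow0$ we have $f(x)e^{\tau x}\to f(x)$ in $L^2(\R)$, by dominated convergence. So the boundary value of $G$ is $e^{-i\gamma s^3/12}g(s)$, with $g$ as in \eqref{barg}. This function is in $L^2$. Hence $\varphi\in L^2(0,\infty)$ and $f\in\calH_S$.
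\end{proof}

\subsection{Approximation by polynomials}
Suppose that functions $\phi_n$ satisfy \eqref{loc}. On a fixed disc, $\phi_n-2y^2$ differs from a harmonic function by the potential of $\Delta\phi_n-1$. So there are radii $r_n\to\infty$ and functions $h_n$, holomorphic in $D(0,r_n)$, with
\begin{equation}\label{gauge}\sup_{D(0,r_n)}|\phi_n-2\re h_n-2y^2|\to0.\end{equation}

\begin{lem}\label{approx}
Let $\psi_n$ be the obstacle function of mass $n$ for $\phi_n$, and suppose that $\phi_n-\psi_n\to u_S$ locally uniformly, for a model set $S$. Then for each $f\in\calH_S$ there are $q_n\in\calP_{n-1}$ and radii $t_n\to\infty$, $t_n\le r_n$, such that
$$\int|q_n-\1_{D(0,t_n)}fe^{h_n}|^2e^{-\phi_n}\,dA\to0.$$
In particular, $q_ne^{-h_n}\to f$ locally uniformly and $\int|q_n|^2e^{-\phi_n}dA\to\|f\|^2$.
\end{lem}

\begin{proof}
We use H\"ormander's estimate \cite[Section 4.2]{H}. If $\Psi$ is subharmonic on $\C$ and $\Delta\Psi\ge\lambda>0$ on an open set outside which $\omega$ vanishes, then $\dbar v=\omega$ has a solution with $\int|v|^2e^{-\Psi}\le\lambda^{-1}\int|\omega|^2e^{-\Psi}$.

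By a diagonal argument we may assume that $f$ is as in Lemma \ref{PW}(b). Fix a disc $D_0=D(z_0,r)$, $r\le1$, with closure in the interior of $S$. By Lemma \ref{comp}, $\Delta\psi_n\ge\frac12$ on $D_0$ for large $n$.

For large $t$, let $\nu_0$ and $\nu_t$ be the uniform probability measures on $D_0$ and on the annulus $\Omega_t=\{t<|z-z_0|<2t\}$. Put
$$\Gamma(z)=\int\log|z-w|^2\,d(\nu_t-\nu_0)(w),\qquad\Psi=\psi_n+\tfrac12r^2\,\Gamma.$$
Both measures are radial about $z_0$, so $0\le\Gamma\le2\log t+C$. The function $\Psi$ is subharmonic, and $\Delta\Psi\ge r^2/(6t^2)$ on $\Omega_t$.

Let $\chi$ be a cutoff function, equal to $1$ on $D(z_0,t)$ and to $0$ outside $D(z_0,2t)$, with $|\dbar\chi|\le C/t$. Solve $\dbar v=fe^{h_n}\dbar\chi$ with the weight $\Psi$. Since $\psi_n-2\re h_n\to\psi_S$ locally uniformly, we get for $n\ge n(t)$
$$\int|v|^2e^{-\psi_n}\,dA\le Ct\int|v|^2e^{-\Psi}\,dA\le Ct\int_{\Omega_t}|f|^2e^{-\psi_S}\,dA\le C/t.$$
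The function $q=\chi fe^{h_n}-v$ is entire and $\int|q|^2e^{-\psi_n}dA<\infty$. As $\psi_n\le2n\log|z|+O(1)$, it belongs to $\calP_{n-1}$. Since $e^{-\phi_n}\le e^{-\psi_n}$, the lemma follows on letting $t\to\infty$ slowly with $n$.
\end{proof}

\section{Limiting kernels}\label{lim}

\subsection{The space of a limiting kernel}
Assume \eqref{loc} and take $h_N$ as in \eqref{gauge}. Let $\mathcal E_N$ be the space of functions $f=qe^{-h_N}$, $q\in\calP_{N-1}$, with norm $\|f\|_N^2=\int|q|^2e^{-\phi_N}dA$. Its reproducing kernel $L_N$ satisfies
$$R_N(z)=L_N(z,z)e^{-2y^2+o(1)}.$$
The kernels $L_N$ are locally uniformly bounded, by the sub-mean inequality. We pass to a subsequence along which $L_N\to L$ locally uniformly, so that $R_N\to R=L(z,z)e^{-2y^2}$.

As in \cite{AKM}, let $\calH_*$ be the Hilbert space with reproducing kernel $L$, and let $\|\cdot\|_*$ be its norm. Put $\calH_0=\{f\in\calH_*\,;\,\|f\|_*=\|f\|\}$.

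If $f_N\in\mathcal E_N$ have bounded norms and $f_N\to f$ locally uniformly, then testing against finite combinations of kernel functions gives
\begin{equation}\label{lsc}f\in\calH_*,\qquad\|f\|_*\le\liminf\|f_N\|_N.\end{equation}
Conversely, each $f\in\calH_*$ is such a limit with $\|f_N\|_N\to\|f\|_*$. This is clear for finite combinations of kernel functions, and follows in general by a diagonal argument.

\begin{lem}\label{div}
We have $\|f\|\le\|f\|_*$ on $\calH_*$, and $\calH_0$ is a closed subspace of $\calF$. If $f\in\calH_*$ and $f(w)=0$, then $f/(z-w)\in\calH_0$.
\end{lem}

\begin{proof}
Take $f_N\to f$ with $\|f_N\|_N\to\|f\|_*$. Fatou's lemma gives $\|f\|\le\|f\|_*$. Thus $\calH_0$ is the null space of a bounded non-negative form on $\calH_*$, so it is linear and complete.

If $f\ne0$ and $f(w)=0$, then $f_N$ has a zero $w_N\to w$ by Hurwitz's theorem, and $f_N/(z-w_N)\in\mathcal E_N$. The region $|z-w|>t$ contributes $O(t^{-2})$ to the squared norm of this quotient, uniformly in $N$. So its norm tends to $\|f/(z-w)\|$, and \eqref{lsc} applies.
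\end{proof}

\subsection{Proof of Theorem \ref{select}}
Let $u_N=\phi_N-\psi_N$. These functions vanish on $S_N$, so Lemma \ref{comp} applies, and every limit $u$ vanishes on $S$. The convex set $\{u=0\}$ then has interior points. By Lemma \ref{comp} it is the limit of the sets $S_N$, so it equals $S$. By Theorem \ref{sakai}, $S$ is a model set and $u_N\to u_S$.

Consider any limiting kernel $L$. Lemma \ref{approx} and \eqref{lsc} give $\calH_S\subset\calH_0$.

For the opposite inclusion, let $q\in\calP_{N-1}$ satisfy $\int|q|^2e^{-\phi_N}dA\le1$. On $D(0,2)$ both $R_N$ and $u_N$ are uniformly bounded, so $\log|q|^2\le\psi_N+C$ there. For a large constant $M$, define $s=\psi_N$ when $|z|\le1$ and
$$s=\max\{\psi_N,\ \log|q|^2-k\log|z|-M\},\qquad|z|>1.$$
Then $s=\psi_N$ on $D(0,2)$, so $s$ is subharmonic on $\C$. Also $s\le\psi_N$ on $S_N$ by \eqref{temp}. The principle of domination gives $s\le\psi_N$ everywhere, that is,
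\begin{equation}\label{BW}R_N(z)\le C(1+|z|)^ke^{-u_N(z)},\qquad z\in\C.\end{equation}
Hence $L(z,z)\le C(1+|z|)^ke^{\psi_S}$, and $\calH_*\subset\calH_S$ by Lemma \ref{PW}(a). So $\calH_*=\calH_S$ with equal norms, and $R=R_S$. \qed

\subsection{Subspaces generated by one function}
For $F\in\calF$, let $\calM_F$ be the closed span in $\calF$ of the quotients of $F$ by non-constant polynomials which divide it. These spaces are considered in \cite{ABBH}.

\begin{lem}\label{gen}
If $F\in\calF\setminus\{0\}$ has infinitely many zeros, then there is a model set $S$ with $|F|^2\le Ce^{\psi_S}$ and $\calH_S\subset\calM_F$.
\end{lem}

\begin{proof}
We may assume that $|F|^2\le e^{2y^2}$. List the zeros $\lambda_1,\lambda_2,\dots$ by increasing modulus, with multiplicity, and put
$$P_n=\prod_{j\le n}(z-\lambda_j),\qquad F_n=F/P_n,\qquad\phi_n=2y^2-\log|F_n|^2.$$
In $D(0,|\lambda_{n+1}|)$ we have $\Delta\phi_n=1$, and \eqref{gauge} holds exactly with $e^{h_n}=1/F_n$.

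Since $\log|P_n|^2\le\phi_n$, the obstacle function $\psi_n$ of mass $n$ exists and $\psi_n\ge\log|P_n|^2$. In that disc we therefore have
$$0\le\phi_n-\psi_n\le2y^2-\log|F|^2.$$
By Lemma \ref{comp}, a subsequence of $\phi_n-\psi_n$ converges to a global solution $u$, and $\log|F|^2\le2y^2-u$.

The subharmonic function $2y^2-u$ has Laplacian $\1_S$, where $S=\{u=0\}$. If $S$ had finite area, the circular means of this function would be $O(\log r)$. By Jensen's formula, $F$ would then have finitely many zeros. So $S$ has infinite area, and it is a model set by Theorem \ref{sakai}.

For $f\in\calH_S$, Lemma \ref{approx} along the subsequence gives $q_n\in\calP_{n-1}$ with $\|q_nF_n-f\|\to0$. Finally, $\calP_{n-1}F_n$ is the span of $F_1,\dots,F_n$, which lies in $\calM_F$.
\end{proof}

\subsection{Proof of Theorem \ref{class}}
Suppose that $\calH_*\ne\{0\}$. By Lemma \ref{div} its elements have no common zero, so $L(z,z)>0$. We first find one element which is nearly as large as the kernel everywhere. The argument is a simple substitute for a plank theorem.

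Cover $\C$ by closed discs $D_j$, $j\ge1$, of diameter at most $C/(1+|z|)$ for $z\in D_j$, numbered so that $j\le C(1+|z|)^4$ for $z\in D_j$. Let $z_j$ maximize $L(z,z)$ over $D_j$, and put $e_j=L(\cdot,z_j)/\sqrt{L(z_j,z_j)}$. Consider
$$F=\sum_jj^{-2}\omega_je_j\in\calH_*,$$
where the $\omega_j$ are independent and uniformly distributed in the unit disc. Conditioning on all variables but $\omega_j$, we see that $|\langle F,e_j\rangle_*|<\frac12j^{-3}$ has probability at most $\frac14j^{-2}$. These probabilities sum to less than $1$. So we can fix $F$ with
$$\max_{z\in D_j}L(z,z)\le4j^6|F(z_j)|^2\qquad\text{for all }j.$$
A function $\psi$ with $|\nabla\psi|\le C(1+|z|)$ has uniformly bounded oscillation on the discs $D_j$. For such $\psi$ we thus have
\begin{equation}\label{plank}|F|^2\le C(1+|z|)^ke^\psi\quad\Longrightarrow\quad L(z,z)\le C'(1+|z|)^{k+24}e^{\psi(z)}.\end{equation}

Suppose that $F$ has infinitely many zeros, and take $S$ as in Lemma \ref{gen}. By \eqref{plank} and Lemma \ref{PW}(a), $\calH_*\subset\calH_S$. By Lemmas \ref{gen} and \ref{div},
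\begin{equation}\label{chain}\calH_S\subset\calM_F\subset\calH_0\subset\calH_*\subset\calH_S.\end{equation}
So $\calH_*=\calH_S$ with equal norms, which is case (ii).

Otherwise, by Hadamard's theorem, $F$ is a polynomial times $e^g$ with $g\in\calP_2$. By \eqref{plank} with $\psi=2\re g$, the space $e^{-g}\calH_*$ consists of polynomials of bounded degree. Let $n$ be the largest degree that occurs. Dividing out zeros one at a time, we get $e^g\calP_{n-1}\subset\calH_0$ and $\calH_*=e^g\calP_n$.

Put $W=2y^2-2\re g$. Since $e^g\in\calF$, the function $e^{-W}$ is integrable, so $W\to\infty$. The non-negative form $\|f\|_*^2-\|f\|^2$ vanishes on $e^g\calP_{n-1}$. Hence $e^gq_0,\dots,e^gq_n$ are orthogonal in $\calH_*$, the first $n$ have norm $1$, and the last has norm at least $1$. This is case (iii). \qed

\subsection{Nearly invariant subspaces}
Call a closed subspace $\calM\subset\calF$ \emph{nearly invariant} if $f/(z-w)\in\calM$ whenever $f\in\calM$ and $f(w)=0$. For nonzero subspaces, this is the notion of a nearly invariant subspace without common zeros in \cite{ABBH}. That paper gives infinite-dimensional examples and asks, for a scale of Fock-type spaces, whether every such subspace has the form $\calM_F$.

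\begin{thm}\label{near}
The nonzero nearly invariant subspaces of $\calF$ are the spaces $\calH_S$, where $S$ is a model set, and the spaces $e^g\calP_n$, where $g\in\calP_2$ and $e^g\in\calF$. Each of them equals $\calM_F$ for some $F\in\calF$.
\end{thm}

\begin{proof}
The spaces $\calH_S$ are nearly invariant by Lemma \ref{PW}(a). Conversely, the proof of Theorem \ref{class} used only the properties in Lemma \ref{div}, so it applies with $\calH_*=\calH_0=\calM$. The last statement follows from \eqref{chain}; for $e^g\calP_n$, take $F=e^g(z^{n+1}-1)$.
\end{proof}

\section{Bulk scaling limits}\label{bsl}

We now prove Theorem \ref{bulk}. Write $\kappa=\kappa_N$; note that $\kappa=O(N)$. Condition \eqref{loc} follows from (B3). Near $p$ we have $R_N\le C$ by the sub-mean inequality. Elsewhere $|z|\ge C^{-1}\sqrt N$, so (B4) gives \eqref{temp}. It remains to find the shape of the droplet, which we do in the coordinate $\xi+i\eta$.

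\subsection{Comparison of obstacle functions}
Near $0$, the function $\check V$ is a harmonic function plus the potential of a bounded density on $\R$. So it is continuous, equals $V$ on $\R$, and satisfies $\check V(\xi+i\eta)\le V(\xi)+C|\eta|$. By (B2), after enlarging $C$,
\begin{equation}\label{two}Q_N\ge\check V-C/\kappa\quad\text{near }0,\qquad\check Q_N\le\check V+C/\kappa\quad\text{on }\R\text{ near }0.\end{equation}
The function $(\check V-\check Q_N-C/\kappa)_+$ vanishes on the droplet and is therefore subharmonic near $0$. By (B1) it tends to zero uniformly near $0$. Together with Hartogs' lemma, this shows that $\check Q_N\to\check V$ uniformly on a small box $B=\{|\xi|\le r,\ |\eta|\le r/2\}$, on whose real segment $\sigma_V$ is bounded below. Put
\begin{equation}\label{barrier}w=r|\eta|+\xi^2-\eta^2,\qquad\delta_N=4r^{-2}\max_B|\check Q_N-\check V|\to0.\end{equation}
Then $w\ge0$ in $B$ and $w\ge r^2/4$ on $\partial B$. Also, $w$ is harmonic off $\R$, and its Riesz measure has constant density on $\R$. We claim that
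\begin{equation}\label{close}|\check Q_N-\check V|\le C/\kappa+\delta_Nw\qquad\text{in }B.\end{equation}
Indeed, $\check Q_N-\check V-\delta_Nw$ is subharmonic in the upper and lower halves of $B$, and at most $C/\kappa$ on their boundaries. In the other direction, $s=\check V-\delta_Nw-C/\kappa$ is subharmonic in $B$ for large $N$. So $s-\check Q_N$ is subharmonic off the droplet. It is non-positive on $\partial B$, and on the droplet by \eqref{two}. This proves \eqref{close}.

\subsection{The limiting droplet}\label{tld}
Put
$$v_N(z)=\kappa(Q_N-\check Q_N)(z/\kappa),\qquad d_N(z)=\kappa(\check V-\check Q_N)(z/\kappa).$$
By (B2) and \eqref{close}, $v_N(0)$ is bounded. So Lemma \ref{comp} applies; let $S$ be the coincidence set of a limit. By \eqref{close}, $|d_N|\le C+o(1)$ locally uniformly. The measures $\Delta d_N\,dA$ tend to $\sigma_V(p)\,dx|_\R-\1_S\,dA$. Hence, for each $\chi\in C_c^\infty(\C)$ and $t>0$,
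$$\Big|\,t\,\sigma_V(p)\int_\R\chi(x)\,dx-\int_S\chi(z/t)\,dA(z)\Big|\le C\int|\Delta\chi|\,dA.$$
Divide by $t$ and let $t\to\infty$. Among the sets in Theorem \ref{sakai}, this is possible only for a horizontal strip of half-width $h=\frac\pi2\sigma_V(p)$.

So there is a bounded real sequence $y_N$ with $v_N(z+iy_N)\to u_{\Sigma_h}$. In the symmetric case we can take $y_N=0$. The argument is unchanged if $p$ is replaced by points of the arc tending to $p$.

Let $p_N$ be the point with coordinate $iy_N/\kappa$. Since $\kappa\ell_N\to1/\rho$, we get $S_N\to\Sigma_{\rho h}$, and Theorem \ref{select} gives $R_N\to R_{\Sigma_a}$. The last assertion of the theorem follows from Lemma \ref{half} with $\eps_N=\kappa\ell_N$, and Theorem \ref{select}. \qed

\section{Edge scaling limits}\label{esl}

We now prove Theorem \ref{edge}. We must show that the droplet is parabolic on the scale $\kappa_N^{-2}$ and find the curvature of the parabola. The main tool is the loop equation for the equilibrium measure, in which the non-Hermitian correction has a definite sign.

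Write $\kappa=\kappa_N$, $\sigma_N=\sigma_{Q_N}$ and $U=Q_N-\check Q_N$, and let $N$ be large. Primes denote derivatives along $\R$.

\subsection{Auxiliary estimates}
Let $V[t,\xi]=(V'(t)-V'(\xi))/(t-\xi)$, which is a $C^1$ function, and put
$$X(t)=\tfrac14V'(t)^2-\int V[t,\xi]\,d\sigma_V(\xi).$$
The Hermitian loop equation (see \cite[Section 11.2]{PS}) says that $\pi^2\sigma_V^2=\max\{-X,0\}$, and that $X=\frac14((V-\check V)')^2$ off $S_V$. So $\sigma_V$ is continuous, $X(E)=0$ and $X'(E)=\alpha^2$. For small $\delta$, it follows that $V>\check V$ on $(E,E+3\delta]$.

Since $\sigma_V$ is bounded, $\check V(\xi+i\eta)\le\check V(\xi)+C|\eta|\le Q_N(\xi+i\eta)+C/\kappa$. Also $Q_N=V$ on $\R$. Therefore
\begin{equation}\label{glob}\check V-C/\kappa\le\check Q_N\le\check V,\qquad U\ge(V-\check V)(\xi)+2m\kappa\eta^2-C|\eta|.\end{equation}
Thus $\sigma_N\to\sigma_V$ weakly. The droplets are uniformly bounded, and on them $|\eta|\le C/\kappa$ and $(V-\check V)(\xi)\le C/\kappa$. On bounded sets,
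$$\Delta Q_N=\kappa b_N+O(1+\kappa|\eta|).$$
So $\sigma_N$ has density at most $C\kappa$, and \eqref{loc} and \eqref{temp} hold. We also obtain (B1)--(B4) at bulk points when $\kappa=O(N)$.

Write $p_N=E_N+i\eta_0$, where by symmetry we may assume $\eta_0\ge0$. Then $E_N\to E$. The droplet splits into a near part $S'$, where $E-\delta\le\xi\le E_N$, and a far part, where $\xi<E-\delta$ or $\xi>E+3\delta$.

\begin{lem}\label{aux}
(a) The function $\partial_\eta\check Q_N(\xi+i\eta)+C\eta$ is non-decreasing in $\eta$. (b) We have $|U'(E_N)|\le o(1)\,\kappa\eta_0$.
\end{lem}

\begin{proof}
(a) We use a classical translation argument. For real $t$ with $|t|\le1$, the function
$$\check Q_N(\zeta+t)+\check Q_N(\zeta-t)-2\check Q_N(\zeta)$$
is subharmonic off the droplet and vanishes at infinity. On the droplet it is at most $Q_N(\zeta+t)+Q_N(\zeta-t)-2Q_N(\zeta)\le Ct^2$. Hence $\partial_\xi^2\check Q_N\le C$ on $\C$, and $\partial_\eta^2\check Q_N\ge-C$ by subharmonicity.

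(b) If $\eta_0=0$, then $U\ge0$ vanishes at $E_N$, so $U'(E_N)=0$. Otherwise apply Lemma \ref{comp} to $U(E_N+\eta_0z)/(\kappa\eta_0^2)$. Every limit vanishes at $\pm i$. By convexity of the coincidence set, it vanishes at $0$ together with its gradient.
\end{proof}

\subsection{The loop equation}
\begin{lem}\label{loop}
For $E_N<t\le E+\delta$ we have $\frac14U'(t)^2=X_N(t)+Y_N(t)$, where $X_N\to X$ in $C^1_{\mathrm{loc}}(\R)$ and
\begin{equation}\label{Y}Y_N'(t)\le C,\qquad|Y_N'(t)|\le C\kappa\int_{S'}\frac{\eta^2}{(t-\xi)^3}\,d\sigma_N+\frac C\kappa.\end{equation}
\end{lem}

\begin{proof}
The Cauchy transform $\calC_N(\zeta)=\int(\zeta-\zeta')^{-1}d\sigma_N(\zeta')$ equals $\partial\check Q_N$. So it equals $\partial Q_N$ on the droplet, and by symmetry it equals $\frac12(V'-U')$ on $\R$. Partial fractions give
$$\calC_N(t)^2=2\int\frac{\calC_N(\zeta)}{t-\zeta}\,d\sigma_N(\zeta),\qquad\text{whence}\qquad
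\tfrac14U'(t)^2=\tfrac14V'(t)^2-\int\re\frac{V'(t)-2\partial Q_N(\zeta)}{t-\zeta}\,d\sigma_N.$$
Inserting \eqref{pot}, we obtain the stated identity with
\begin{gather*}
X_N(t)=\tfrac14V'(t)^2-\int V[t,\xi]\,d\sigma_N,\qquad Y_N(t)=\kappa\int\frac{\eta^2\beta(t,\zeta)}{|t-\zeta|^2}\,d\sigma_N,\\
\beta(t,\zeta)=4b_N+2\eta\,\partial_\eta b_N+2(t-\xi)\,\partial_\xi b_N+V[t,\xi]/\kappa.
\end{gather*}
The convergence of $X_N$ follows from $\sigma_N\to\sigma_V$. The functions $\beta$ and $\partial_t\beta$ are bounded, and $\beta>0$ for $\zeta\in S'$ if $\delta$ is small. Now
$$Y_N'(t)=\kappa\int\eta^2\Big(\frac{\partial_t\beta}{|t-\zeta|^2}-\frac{2(t-\xi)\beta}{|t-\zeta|^4}\Big)\,d\sigma_N.$$
The far part contributes $O(1/\kappa)$, which gives the second bound in \eqref{Y}. On $S'$ the second term is non-positive. The first term contributes at most
$$C\kappa^2\int_{|\eta|\le C/\kappa}\int_\R\frac{\eta^2}{(t-\xi)^2+\eta^2}\,d\xi\,d\eta\le C.\qedhere$$
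\end{proof}

\begin{lem}\label{height}
On $S'$ we have $|\eta|\le C\kappa^{-1}\sqrt{E_N-\xi+\kappa^{-2}}$.
\end{lem}

\begin{proof}
Let $r_*$ be the smallest $r\ge\kappa^{-2}$ such that $4|\eta|\le E_N-\xi+r$ on $S'$. Then $r_*=O(1/\kappa)$. Put $\eps=|U'(E_N)|$. Integrating the first bound in \eqref{Y}, we find
$$|U'(E_N+r)|\le\eps+C\sqrt r,\qquad0\le r\le\delta/2.$$

Let $r_*\le r\le\delta/4$ and $E_N+r\le t\le E_N+2r$. For $\zeta\in S'$ we have $4|\eta|\le t-\xi$, and so $\re(t-\zeta)^{-2}\ge C^{-1}(E_N-\xi+r)^{-2}$. Integrating $-\calC_N'(t)=\int\re(t-\zeta)^{-2}d\sigma_N$ over these $t$ gives
\begin{equation}\label{pois}
r\int_{S'}\frac{d\sigma_N}{(E_N-\xi+r)^2}\le C\big(\calC_N(E_N+r)-\calC_N(E_N+2r)+r\big)\le C(\eps+\sqrt r).
\end{equation}

Now let $\zeta_1=\xi_1+i\eta_1\in S'$ with $\eta_1\ge0$, and put $r=E_N-\xi_1+r_*$. We claim that
\begin{equation}\label{hb}\kappa\eta_1\le C(\eps+\sqrt r).\end{equation}
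This is clear if $r>\delta/4$, so suppose that $r\le\delta/4$. Since $\eta_1\le r$, Lemma \ref{aux}(a) gives
$$m\kappa\eta_1\le\partial_\eta Q_N(\zeta_1)=\partial_\eta\check Q_N(\zeta_1)\le\partial_\eta\check Q_N(\xi_1+ir)+Cr.$$
With $d=\xi_1-\xi$, the symmetry of $\sigma_N$ yields
$$\partial_\eta\check Q_N(\xi_1+ir)=\int\frac{2r(d^2+r^2-\eta^2)}{(d^2+(r-\eta)^2)(d^2+(r+\eta)^2)}\,d\sigma_N.$$
On $S'$ we have $4|\eta|\le|d|+r$ and $E_N-\xi+r\le|d|+2r$. So the integrand is at most $Cr(E_N-\xi+r)^{-2}$ there. The far part contributes $O(r)$. Thus \eqref{hb} follows from \eqref{pois}.

Take $\zeta_1=p_N$ in \eqref{hb} and use Lemma \ref{aux}(b). We get $\kappa\eta_0\le C\sqrt{r_*}$, and then $\eps\le C\sqrt{r_*}$. Hence
$$\kappa|\eta|\le C\sqrt{E_N-\xi+r_*}\qquad\text{on }S'.$$
If $r_*>\kappa^{-2}$, then by minimality some point of $S'$ has $4|\eta|=E_N-\xi+r_*$. At that point the last inequality gives $r_*\le C\kappa^{-2}$.
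\end{proof}

\subsection{Proof of Theorem \ref{edge}}
Put $v_N(z)=\kappa^3U(E_N+\kappa^{-2}z)$. These functions vanish at the points $i\kappa^2\eta_0$, which are bounded by Lemma \ref{height}. So Lemma \ref{comp} applies. Let $v$ be a limit and $S$ its coincidence set; both are symmetric about $\R$.

For fixed $x\ge1$ and $t=E_N+\kappa^{-2}x$, Lemma \ref{height} and \eqref{Y} give
$$|Y_N'(t)|\le\frac C\kappa\int_{x\kappa^{-2}}^\infty r^{-3/2}\,dr+\frac C\kappa\le Cx^{-1/2}+\frac C\kappa.$$
Since $U'(t)=\kappa^{-1}v_N'(x)$ and $X_N'(t)\to\alpha^2$, Lemma \ref{loop} implies
\begin{equation}\label{asym}\tfrac14v'(x)^2=\alpha^2x+O(\sqrt x),\qquad x\to+\infty.\end{equation}

We compare with the symmetric solutions in Theorem \ref{sakai}. Unless $S$ is a parabolic region opening to the left, $v'(x)$ is an affine function plus $o(1)$ as $x\to+\infty$, which contradicts \eqref{asym}. So $S$ is a real translate of some $\Pi_\gamma$ with $\gamma>0$. It is the limit of the rescaled sets $S'$, which lie in $\{x\le0\}$ and contain $i\kappa^2\eta_0$. Hence $S=\Pi_\gamma$ and $\kappa^2\eta_0\to0$.

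By \eqref{minf}, for $x>0$ we have $v'(x)=2\tau$, where $\frac14\gamma\tau^2+\frac12\tau=x$. So $\frac14v'(x)^2\sim4x/\gamma$, and \eqref{asym} gives $\gamma=4/\alpha^2$. In particular the whole sequence $v_N$ converges.

Finally, put $\eps_N=\kappa^2\ell_N=(\kappa^3/N)^{1/2}$, which tends to $\alpha^2/(8c^3)$. Then
$$\phi_N(z)-\psi_N(z)=\eps_N^{-2}\,v_N(i\kappa^2\eta_0+\eps_Nz).$$
If $c<\infty$, it follows that $S_N\to\Pi_{1/(2c^3)}$. If $c=\infty$, Lemma \ref{half} shows that every limit of $S_N$ is a half-plane with $0$ on its boundary. It lies in $\{x\le0\}$, so $S_N\to\Pi_0$. In both cases Theorem \ref{select} completes the proof. \qed

\section{Further results and concluding remarks}\label{crem}

\subsection{Fixed potentials}
The next result extends the soft edge theorems of \cite{HW,CW} to non-analytic potentials, with no assumption on the shape of the rest of the droplet.

\begin{thm}
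Let $Q_N=Q$ be of class $C^2$ near $S_Q$. Let $p\in\partial S_Q$ be a point where $\Delta Q(p)>0$ and $S_Q$ has positive upper area density. Then $R_N\to\frac12\erfc(\sqrt2\,x)$ locally uniformly, for $p_N=p$, $\ell_N=(N\Delta Q(p))^{-1/2}$ and suitable $\theta_N$.
\end{thm}

\begin{proof}
Choose $r_N\to0$ with $\ell_N/r_N\to0$, such that the density of $S_Q$ in $D(p,r_N)$ is bounded below. Apply Lemma \ref{half} to convergent subsequences of $(Q-\check Q)(p+r_Nz)/(r_N^2\Delta Q(p))$, and then apply Theorem \ref{select}.
\end{proof}

Theorem \ref{select} also covers the moving points of \cite{AKMW}, which approach a cusp or a double point so that the rescaled droplets tend to a strip $S$. The limit is then $R_S$, with the width predicted there.

\subsection{Cross-sections and hard edges}
Let $Q_N$ be as in \eqref{pot} and let $\sigma_V(p)>0$. Suppose that $\rho=\lim\sqrt{N/\Delta Q_N(p)}\in(0,\infty)$, and put $a=\frac\pi2\rho\,\sigma_V(p)$. We rescale about $p$.

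By \eqref{BW} and \eqref{glob}, $R_N(iy)\le Ce^{-y^2/C}$. So Theorem \ref{bulk} and dominated convergence give the cross-section convergence
$$\frac1N\int_\R\bfR_N(p+i\eta)\,d\eta\to\pi\sigma_V(p).$$

For the confined gas, \cite[Theorem 8.4]{AB} identifies the limit assuming cross-section convergence and translation invariance. Neither assumption is needed for these potentials.

\begin{thm} (``\emph{Hard edge bulk limit}'')
In the above setting, redefine $Q_N$ to be $+\infty$ outside $S_{Q_N}$. Then, locally uniformly for $|y|<a$,
$$R_N(z)\to\tfrac1{\sqrt{2\pi}}\int_{-2a}^{2a}\frac{e^{-\frac12(2y-t)^2}}{\Theta(t)}\,dt,\qquad\Theta(t)=\tfrac1{\sqrt{2\pi}}\int_{-2a}^{2a}e^{-\frac12(t-s)^2}\,ds.$$
\end{thm}

\begin{proof}
In this proof $Q_N$ and $h_N$ refer to the unconfined potential. For $f$ as in \eqref{barg},
$$\|f\|_a^2:=\int_{\Sigma_a}|f|^2e^{-2y^2}dA=\sqrt{2\pi}\int|g|^2\Theta\,dt.$$
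So the asserted limit is $e^{-2y^2}\sup\{|f(z)|^2\,;\,f\in\calH_{\Sigma_a},\ \|f\|_a\le1\}$. The lower bound follows from Lemma \ref{approx}, since $\1_{S_N}\to\1_{\Sigma_a}$ in $L^1_{\mathrm{loc}}$.

For the upper bound, let $q_N\in\calP_{N-1}$ satisfy $\int_{S_{Q_N}}|q_N|^2e^{-NQ_N}dA=\ell_N^2$. Let $J\subset\{\sigma_V>0\}$ be a finite union of compact intervals, and let $V_J$ equal $V$ on $J$ and $+\infty$ elsewhere. By Subsection \ref{tld}, for large $N$ the droplet contains discs of radius comparable to $1/N$ about all points of $J$. So $|q_N|^2\le C_Je^{NV}$ on $J$, and $\frac1N\log|q_N|^2\le\check V_J+O(1/N)$ on $\C$.

As $J$ increases to $\{\sigma_V>0\}$, the functions $\check V_J$ decrease to $\check V$, by domination. The convergence is locally uniform by Dini's theorem. Thus $\frac1N\log|q_N|^2\le\check V+o(1)$ in the box $B$ of Section \ref{bsl}. The maximum principle in the two halves of $B$ improves this to
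$$\tfrac1N\log|q_N|^2\le\check V+C/N+o(1)\,w,$$
with $w$ as in \eqref{barrier}. By \eqref{glob}, the functions $(q_N\circ T_N)e^{-h_N}$ therefore form a normal family, and every limit $f$ obeys $|f|^2\le Ce^{\psi_{\Sigma_a}}$ and $\|f\|_a\le1$. The Paley--Wiener theorem gives $f\in\calH_{\Sigma_a}$, as required.
\end{proof}

\subsection{Concluding remarks}\label{rems}
The list in Theorem \ref{class} cannot be shortened. Theorems \ref{bulk} and \ref{edge} realize all model sets. For case (iii), let $e^{-\phi_N}$ equal $e^{-W}$ when $|z|\le N$, a constant $c_N$ when $N^2\le|z|\le2N^2$, and $0$ elsewhere. Choose $c_N$ so that this annulus contributes $\lambda$ to the squared norm of $z^n$. The limiting space is then $\calP_n$ with squared norm $\int|q|^2e^{-W}dA+\lambda|q^{(n)}/n!|^2$. This gives every $\mu\in(0,1)$, and letting $\lambda\to0$ slowly gives $\mu=1$.

Some questions are not settled here. We classify limiting kernels, and do not prove that every abstract solution of Ward's equation is such a kernel. Theorem \ref{edge} uses symmetry about $\R$. We have not treated the ranges $\kappa_N\gg N$ in the bulk and $\kappa_N\gg N^{1/3}$ at the edge, where the sine and Airy processes should appear under a different rescaling. All our arguments are confined to the determinantal case.

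\end{document}
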